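\documentclass[a4paper,aps,onecolumn,notitlepage,pre]{revtex4-1}
\usepackage{amsmath,amssymb,mathtools}
\newcommand{\Bm}{\mathbf m}
\newcommand{\Bb}{\mathbf b}
\newcommand{\Br}{\mathbf r}
\newcommand{\Bx}{\mathbf x}
\newcommand{\By}{\mathbf y}
\newcommand{\Bz}{\mathbf z}
\newcommand{\Bu}{\mathbf u}
\newcommand{\Bv}{\mathbf v}
\newcommand{\Bn}{\mathbf n}
\newcommand{\BF}{\mathbf F}
\newcommand{\mB}{\mathcal B}
\newcommand{\mR}{\mathcal R}
\newcommand{\T}{\mathsf T^d}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Correlation functions of the Euclidean bipartite matching problem:\\ a proof in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Caracciolo and Sicuro predicted, from a linearization ansatz, that the correlation function of the optimal matching ray on the flat hypertorus is proportional to the Green's function of the Laplacian when the cost is quadratic. Rigorous results on the fluctuations of the transport field have so far been limited to dimension $d\le3$. We prove the prediction, in the sense of distributions, for every $d\ge2$, in both the Poisson--Poisson and the grid--Poisson problem, and we show that the field of rays converges to a curl--free Gaussian free field. At length scale $\delta$ the relative error of the ansatz is at most $N^{-1/d}/\delta$ up to logarithms, so the ansatz holds almost down to the distance between neighboring points. The longitudinal part of the correlation function has the same limit for all cost exponents $1<p<4$. The proofs rest on two correlation inequalities, which we derive from Alexandrov's inequality for permanents.
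\end{abstract}
\maketitle

\section{The matching problem and its correlations: an introduction}

Given two sets of $N$ objects and a cost for each mixed pair, the \textit{assignment problem} asks for the one-to-one correspondence of least total cost. A single instance can be solved in polynomial time \cite{Kuhn}, and for independent random costs the large $N$ limit is well understood \cite{MP,Aldous}.

In the \textit{Euclidean bipartite matching problem} (\textsc{Ebmp}) the objects are points, $\mR=\{\Br_i\}$ and $\mB=\{\Bb_i\}$, which we place on the flat hypertorus $\T=\R^d/\Z^d$ with $d\ge2$ and $N\ge2$. The cost of a pair is the $p$-th power of its distance. In the Poisson--Poisson (PP) problem all points are independent and uniform. In the grid--Poisson (\textsc{gP}) problem $\mR$ is instead the cubic lattice of spacing $1/L$. In both cases we write $L\coloneqq N^{1/d}$. The \textit{optimal matching ray} $\Bm_i\in\R^d$ is the shortest vector joining $\Br_i$ to its optimal partner. The average optimal cost obeys, for every $p\geq1$ \cite{AKT,Talagrand,Ledoux,GT},
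\begin{equation}\label{scaling}
\E\,\frac1N\sum_i|\Bm_i|^p\lesssim\ell_N^p,\qquad
\ell_N\coloneqq\begin{cases}\sqrt{\ln N/N}&\text{for }d=2,\\ N^{-1/d}&\text{for }d\ge3.\end{cases}
\end{equation}
(Both cases follow, by the triangle inequality, from the same bound for the transport of random points to the uniform measure.) Here $\E$ is the average over the points, and $\lesssim$ hides a constant that depends only on $d$ and $p$.

We are interested in the field of rays and in its correlation function,
\begin{equation}
\Bm(\Bx)\coloneqq\frac1N\sum_i\Bm_i\,\delta^{(d)}(\Bx-\Br_i),\qquad
C_d(\Bx)\coloneqq\frac1{N^2}\,\E\sum_{i,j}\Bm_i\cdot\Bm_j\,\delta^{(d)}(\Bx-\Br_i+\Br_j).
\end{equation}
Thus $C_d$ is the average of $\Bm_i\cdot\Bm_j$ at separation $\Bx$, weighted by the distribution of the separations. We set $e_\Bn(\Bx)\coloneqq e^{-2\pi\mathrm i\Bn\cdot\Bx}$ and $\hat f(\Bn)\coloneqq\int fe_\Bn$ for $\Bn\in\Z^d$, so that $\hat C_d(\Bn)=\E|\hat\Bm(\Bn)|^2$.

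Let $\rho_\mR$ and $\rho_\mB$ be the empirical probability measures of the two sets. Put $\rho\coloneqq\rho_\mR-\rho_\mB$ and $\nu\coloneqq2$ in the PP case, and $\rho\coloneqq1-\rho_\mB$ and $\nu\coloneqq1$ in the \textsc{gP} case. Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} proposed the ansatz $\Bm\approx\nabla\phi$, where $\Delta\phi=\rho$. From it Caracciolo and Sicuro \cite{CS} deduced, for all $d$,
\begin{equation}\label{prediction}
C_d(\Bx)\approx-\frac\nu NG_d(\Bx),\qquad G_d(\Bx)\coloneqq-\sum_{\Bn\ne\mathbf0}\frac{e_\Bn(\Bx)}{4\pi^2|\Bn|^2},
\end{equation}
and gave numerical support in low dimension. The case $d=1$ is exactly solved \cite{BCS,CS1}.

In $d=2$ the ansatz has been justified for the cost \cite{AST} and for the transport map \cite{AGT,CM,GHO2}. The result closest to ours is due to Goldman and Huesmann \cite{GH}, who build on Ref.~\cite{GHO}. For the transport of random points to the uniform measure in $d=2,3$, they prove convergence of the displacement to a curl--free Gaussian free field at all mesoscopic scales. They expect the same for $d>3$, but their bound on the relative error at scale $\delta$ is $(\delta/\ell_N)^{d/2-2}$ for $d\geq3$, which is not small when $d\ge4$. Recent central limit theorems for transport potentials and maps also stop at $d=3$ \cite{GMS,Kono}. Other recent works determine the fluctuations of the \emph{cost} of transport to the uniform measure in all dimensions \cite{FM,Feng}, determine the leading cost in $d=2$ for all $p$ \cite{AGGT}, and bound the moments of a single ray \cite{GKT}.

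The threshold $d=4$ has a simple origin. A Fourier mode of $\nabla\phi$ has size $N^{-1/2}$, while the terms neglected by the ansatz are quadratic in the rays and have size $N^{-2/d}$ in absolute value. For $d\ge4$ one must therefore show that these terms cancel.

We prove this cancellation. Define the error of the ansatz in the mode $\Bn$ as
\begin{equation}
\varepsilon(\Bn)\coloneqq N\,\E\big|\hat\Bm(\Bn)-\widehat{\nabla\phi}(\Bn)\big|^2,
\end{equation}
and let $\lambda_N\coloneqq\ell_N(\ln N)^{7/2}$. Our main result is the following. \emph{For $p=2$ and every $d\ge2$, in both the PP and the \textsc{gP} problem,}
\begin{align}
\varepsilon(\Bn)&\lesssim(1+|\Bn|^2)\,\ell_N^2\ln N&&\text{for all }\Bn\in\Z^d,\label{macro}\\
\sum_{|\Bn|\le\Lambda}\varepsilon(\Bn)&\lesssim\Lambda^d\lambda_N^2&&\text{for }1\le\Lambda\le1/\lambda_N.\label{meso}
\end{align}
The first bound implies that $NC_d\to-\nu G_d$ as distributions and that $\sqrt N\,\Bm$ has a Gaussian limit. The second shows that Eq.~\eqref{prediction} holds at scale $\delta$ with relative error $\lambda_N/\delta$, whatever the dimension. For other exponents we prove that, \emph{if $1<p<4$ and $0<|\Bn|<L$,}
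\begin{equation}\label{pgen}
N\,\E\big|2\pi\mathrm i\,\Bn\cdot\hat\Bm(\Bn)-\hat\rho(\Bn)\big|^2\lesssim|\Bn|^4\ell_N^{\gamma}\ln^2N,\qquad\gamma\coloneqq\min\{2p-2,\,4-p\}.
\end{equation}

In Section \ref{finiteT} we put the problem at finite temperature and derive two correlation inequalities and a variance bound. In Section \ref{CF} we obtain Eqs.~\eqref{macro} and \eqref{pgen}, and in Section \ref{MS} we obtain Eq.~\eqref{meso}. We know of no earlier proof of Eq.~\eqref{prediction}, or of the Gaussian limit, for $d\ge4$.

\section{The matching problem at finite temperature and correlation inequalities}\label{finiteT}

\subsection{The Gibbs measure}

Let $X=(\Bx_1,\dots,\Bx_N)$ be one of the two sets, whose points will be random. The other set, $Y=(\By_1,\dots,\By_N)$, is fixed and arbitrary in this section. A \textit{state} consists of a permutation $\pi$ and of rays $\Bu_i\in\By_{\pi(i)}-\Bx_i+\Z^d$. Its energy is $\sum_iw(\Bu_i)$. We use either $w(\Bu)=|\Bu|^p/p$ with $p>1$, or the truncated quadratic cost
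\begin{equation}\label{huber}
w_\tau(\Bu)\coloneqq\begin{cases}|\Bu|^2/2&\text{for }|\Bu|\le\tau,\\ \tau|\Bu|-\tau^2/2&\text{for }|\Bu|>\tau.\end{cases}
\end{equation}
The \textit{force} on the point $\Bx_i$ is $\BF_i\coloneqq\nabla w(\Bu_i)$.

At inverse temperature $\beta\ge1$ the partition function $Z$ is the permanent of the matrix with rows $\mathsf a(\Bx_1),\dots,\mathsf a(\Bx_N)$, where
\begin{equation}
\mathsf a_j(\Bx)\coloneqq\sum_{\Bu\in\By_j-\Bx+\Z^d}e^{-\beta w(\Bu)}>0.
\end{equation}
We write $\av{\cdot}$ for the Gibbs average and $\av{\cdot\,;\cdot}$ for the Gibbs covariance. Differentiation gives
\begin{equation}\label{deriv}
\nabla_{\Bx_i}\ln Z=\beta\av{\BF_i},\qquad \nabla_{\Bx_i}\av{O}=\av{\nabla_{\Bx_i}O}+\beta\av{O;\BF_i},
\end{equation}
where $\Bu_i$ moves oppositely to $\Bx_i$. Our observables are sums
\begin{equation}
O=\sum_ih_i,\qquad h_i\coloneqq h(\Bx_i,\Bu_i),
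\end{equation}
with $h$ real, measurable and bounded by a polynomial in $\Bu$. Given $\pi$, the rays are independent, each with weight $e^{-\beta w}$ on a translate of $\Z^d$. Their Gibbs moments are therefore bounded uniformly in $X$, $Y$, $N$ and $\beta$.

The ground state energy is a Lipschitz function of $X$. Wherever it is differentiable, its gradient equals $-(\BF_i)_i$ in every ground state. Hence, for almost every $X$, the forces of the ground state are unique, and for the power cost so are the rays. All limits $\beta\to\infty$ below are taken at fixed $N$ and follow from this remark by dominated convergence.

\subsection{Two correlation inequalities}

Fix $\Bx_3,\dots,\Bx_N$, and let $\mathcal P(\mathsf a,\mathsf b)$ be the permanent as a function of its first two rows. It is a symmetric bilinear form, which we normalize so that $\mathcal P(\mathsf 1,\mathsf 1)=1$ for $\mathsf 1=(1,\dots,1)$. Since the other rows are positive, Alexandrov's inequality \cite{vanLint} states that
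\begin{equation}
\mathcal P(\mathsf a,\mathsf b)^2\ge\mathcal P(\mathsf a,\mathsf a)\,\mathcal P(\mathsf b,\mathsf b)\qquad\text{for $\mathsf a$ positive and $\mathsf b$ real.}
\end{equation}
Taking $\mathsf a=\mathsf 1$ shows that the form $[\mathsf a,\mathsf b]\coloneqq\mathcal P(\mathsf a,\mathsf 1)\mathcal P(\mathsf b,\mathsf 1)-\mathcal P(\mathsf a,\mathsf b)$ is positive semidefinite. For positive $\mathsf a$ let $\tilde{\mathsf a}\coloneqq\mathsf a/\mathcal P(\mathsf a,\mathsf 1)$. Then $[\tilde{\mathsf a},\tilde{\mathsf a}]=1-\mathcal P(\tilde{\mathsf a},\tilde{\mathsf a})<1$, so for positive $\mathsf a$ and $\mathsf b$
\begin{equation}\label{kernel}
\ln\frac{\mathcal P(\mathsf a,\mathsf b)}{\mathcal P(\mathsf a,\mathsf 1)\mathcal P(\mathsf b,\mathsf 1)}=-\sum_{k\ge1}\frac{[\tilde{\mathsf a},\tilde{\mathsf b}]^k}{k}=-\sum_lg_l(\mathsf a)g_l(\mathsf b).
\end{equation}
The real functions $g_l$ are obtained by diagonalizing $[\cdot,\cdot]$ and expanding its powers. Summed in order of increasing $k$, the series converges with all its derivatives, locally uniformly on positive vectors. This expansion is a form of a classical property of hyperbolic space \cite{FH}. We draw two consequences from it.

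First, let $\dot{\mathsf a}_j(\Bx)\coloneqq\sum_{\Bu\in\By_j-\Bx+\Z^d}h(\Bx,\Bu)e^{-\beta w(\Bu)}$. Then
\begin{equation}
\av{h_1;h_2}=\partial_s\partial_t\ln\mathcal P\big(\mathsf a(\Bx_1)+s\dot{\mathsf a}(\Bx_1),\,\mathsf a(\Bx_2)+t\dot{\mathsf a}(\Bx_2)\big)\Big|_{s=t=0}=-\sum_l\dot g_l(\Bx_1)\dot g_l(\Bx_2),
\end{equation}
with $\dot g_l\coloneqq\dot{\mathsf a}\cdot\nabla g_l(\mathsf a)$. If $\Bx_1$ and $\Bx_2$ are independent and have the same law, the average of the right side is minus a sum of squares. Therefore, \emph{if the points of $X$ are independent and those with indices in $I$ are identically distributed,}
\begin{equation}\label{neg}
\E\Big\langle\sum_{i\in I}h_i;\sum_{i\in I}h_i\Big\rangle\le\sum_{i\in I}\E\av{h_i;h_i}.
\end{equation}

Second, let $\Bv$ be a smooth vector field on $\T$ with $\nabla\cdot\Bv=0$. The operator $\mathcal L\coloneqq\Bv\cdot\nabla$ is antisymmetric on $L^2(\T)$, and $\int\mathcal Lf=0$ for all $f$. By Eq.~\eqref{kernel}, $\ln Z$ equals $-\sum_lg_l(\Bx_1)g_l(\Bx_2)$ plus a function of $\Bx_1$ and a function of $\Bx_2$, where $g_l(\Bx)$ stands for $g_l(\mathsf a(\Bx))$. Because $\int\mathcal Lf=0$, the last two functions drop out of the following integral:
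\begin{equation}
\iint(\mathcal L_{\Bx_1}\ln Z)(\mathcal L_{\Bx_2}\ln Z)\,\dd\Bx_1\dd\Bx_2=\sum_{l,l'}\Big(\int g_{l'}\mathcal Lg_l\Big)\Big(\int g_l\mathcal Lg_{l'}\Big)=-\sum_{l,l'}\Big(\int g_{l'}\mathcal Lg_l\Big)^2\le0.
\end{equation}
Now $\mathcal L_{\Bx_i}\ln Z=\beta\,\Bv(\Bx_i)\cdot\av{\BF_i}$. Dividing by $\beta^2$ and letting $\beta\to\infty$, we find that \emph{for independent uniform points and $\nabla\cdot\Bv=0$ the ground state satisfies}
\begin{equation}\label{trans}
\E\Big(\sum_i\Bv(\Bx_i)\cdot\BF_i\Big)^2\le N\,\E\big(\Bv(\Bx_1)\cdot\BF_1\big)^2.
\end{equation}
The transverse modes of the force thus fluctuate no more than a sum of independent terms.

\subsection{From thermal to sample-to-sample fluctuations}\label{FDT}

We next estimate the effect on $\av O$ of moving one point. Let $P$ be a cube with sides parallel to the axes, possibly the whole hypertorus. Suppose that the points are independent, that $\Bx_1,\dots,\Bx_k$ are uniform on $P$, and that the others have arbitrary laws, point masses included. Call this average $\E'$. For $\Bx\in P$ and $\mu=1,\dots,d$ define
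\begin{equation}
o(\Bx)\coloneqq\E'\big[\av{O-h_1}\,\big|\,\Bx_1=\Bx\big],\qquad
M_\mu(\Bx)\coloneqq\beta\,\E'\big[\av{F_1^\mu;F_1^\mu}\,\big|\,\Bx_1=\Bx\big].
\end{equation}
The function $o$ is $C^1$, and $M_\mu$ is continuous and positive. If $\Var_P$ denotes the variance under the uniform law on $P$, then
\begin{equation}\label{incr}
\Var_P\E'\big[\av O\,\big|\,\Bx_1\big]\le2\Var_Po+2\,\E'\av{h_1^2}.
\end{equation}

By Eq.~\eqref{deriv},
\begin{equation}\label{do}
\partial_\mu o(\Bx)=J(\Bx)-\beta\,\E'\big[\av{h_1;F_1^\mu}\,\big|\,\Bx_1=\Bx\big],\qquad J(\Bx)\coloneqq\beta\,\E'\big[\av{O;F_1^\mu}\,\big|\,\Bx_1=\Bx\big].
\end{equation}
Let $\mathcal J\coloneqq|P|^{-1}\int_PJ^2/M_\mu$, and consider the auxiliary observable $O'\coloneqq\sum_{i\le k}(J/M_\mu)(\Bx_i)F_i^\mu$. The first $k$ points are exchangeable, so $\beta\,\E'\av{O;O'}=k\mathcal J$. Equation \eqref{neg} gives $\beta\,\E'\av{O';O'}\le k\mathcal J$. The Cauchy--Schwarz inequality then yields $\mathcal J\le\beta\,\E'\av{O;O}/k$. It also bounds the square of the second term of $\partial_\mu o$ by $\beta M_\mu(\Bx)\,\E'[\av{h_1;h_1}|\Bx_1=\Bx]$. Altogether,
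\begin{equation}\label{dirichlet}
\mathcal D(o)\coloneqq\sum_\mu\frac1{|P|}\int_P\frac{(\partial_\mu o)^2}{M_\mu}\le2d\beta\left(\frac{\E'\av{O;O}}k+\E'\av{h_1;h_1}\right).
\end{equation}

To pass from $\mathcal D(o)$ to a variance we need a Poincar\'e inequality with weight $1/M_\mu$. (Weighted inequalities of a similar kind enter the stability theory of transport potentials \cite{DM}.) Let $S(s)$ be the supremum of $\int\beta\av{F_1^\mu;F_1^\mu}\,\dd x_1^\mu$ over the direction $\mu$, the segments of length $s$ in that direction, and the positions of $\Bx_2,\dots,\Bx_N$. On such a segment the squared oscillation of $o$ is at most $S(s)\int(\partial_\mu o)^2/M_\mu$. The variance on a cube is at most the sum of the mean variances along the $d$ directions \cite{ES}. Hence, for every cube $Q\subseteq P$ of side $s$,
\begin{equation}\label{poincare}
\Var_Qo\le sS(s)\sum_\mu\frac1{|Q|}\int_Q\frac{(\partial_\mu o)^2}{M_\mu}.
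\end{equation}
The quantity $S(s)$ will stay bounded as $\beta\to\infty$, because Eq.~\eqref{deriv} gives
\begin{equation}\label{sumrule}
\beta\av{F_1^\mu;F_1^\mu}=\frac{\partial\av{F_1^\mu}}{\partial x_1^\mu}+\av{\partial_\mu^2w(\Bu_1)}.
\end{equation}

Suppose now that $P$ has side $s$, that $N_P$ points, including $\Bx_1$, are independent and uniform on $P$, and that the others are fixed outside $P$. Suppose also that $h(\Bx,\cdot)=0$ for $\Bx\notin P$. Reveal the random points one at a time, so that $\Var\av O$ is the sum of the variances of the martingale increments. When $k$ points are left, Eqs.~\eqref{incr}, \eqref{dirichlet} and \eqref{poincare} bound the next increment. After averaging over the revealed points, Eq.~\eqref{neg} gives $\E\av{O;O}\le N_P\,\E\av{h_1;h_1}$. Since $\sum_{k\le N_P}1/k\lesssim\ln N$, we obtain
\begin{equation}\label{variance}
\Var\av O\lesssim N_P\Big(\E\av{h_1^2}+sS(s)\ln N\;\beta\,\E\av{h_1;h_1}\Big).
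\end{equation}

\section{Correlation functions on the hypertorus}\label{CF}

\subsection{The terms neglected by the ansatz}\label{remainder}

Let $w(\Bu)=|\Bu|^p/p$ with $1<p<4$, and take $P=\T$. Assume that
\begin{equation}\label{quadratic}
h(\Bx,\mathbf0)=0,\qquad|\nabla_\Bu h(\Bx,\Bu)|\le A|\Bu|.
\end{equation}
With $\boldsymbol\theta(\Bu)\coloneqq|\Bu|^{4-p}\Bu$ we have
\begin{equation}
|h(\Bx,\Bu)-h(\Bx,\Bu')|^2\le A^2(|\Bu|+|\Bu'|)^2|\Bu-\Bu'|^2\lesssim A^2\big(\boldsymbol\theta(\Bu)-\boldsymbol\theta(\Bu')\big)\cdot\big(\nabla w(\Bu)-\nabla w(\Bu')\big).
\end{equation}
To check the second inequality, normalize $|\Bu|=1$ and $|\Bu'|=t\le1$. Both sides are affine in the cosine of the angle between $\Bu$ and $\Bu'$, so it suffices to note that $(1\pm t)^2\lesssim(1\pm t^{5-p})(1\pm t^{p-1})$.

Averaging over two independent replicas and using Eq.~\eqref{deriv},
\begin{equation}
\beta\av{h_1;h_1}\lesssim A^2\beta\sum_\mu\av{\theta^\mu(\Bu_1);F_1^\mu}=A^2\Big(\nabla_{\Bx_1}\cdot\av{\boldsymbol\theta(\Bu_1)}+(d+4-p)\av{|\Bu_1|^{4-p}}\Big).
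\end{equation}
The divergence integrates to zero, so $\beta\,\E\av{h_1;h_1}\lesssim A^2\,\E\av{|\Bu_1|^{4-p}}$.

It remains to bound $S(1)$. A segment of length one is closed, so only the last term of Eq.~\eqref{sumrule} contributes. For $p\ge2$ this gives $S(1)\lesssim1$. For $p<2$ that term is at most $\operatorname{dist}(\Bx_1,Y)^{p-2}$. Treating separately the parts of the line within distance $1/L$ of $Y$, we get $S(1)\lesssim L^{2-p}+TL^{1-p}$. Here $T$ is the largest number of points of $Y$ within $1/L$ of a line parallel to an axis. For the grid, $T\lesssim L$. For random $Y$, Chernoff's bound applied to $O(L^{d-1})$ fixed tubes gives $T\lesssim L$ outside an event of probability $O(Ne^{-L})$. That event is negligible because $T\le N$.

We insert these bounds in Eq.~\eqref{variance}, let $\beta\to\infty$, and average over $Y$. Optimal rays are bounded by $\sqrt d/2$, so $|\Bu_1|^4\lesssim|\Bu_1|^{4-p}$. By Eq.~\eqref{scaling}, $\E|\Bu_1|^{4-p}$ is $O(\ell_N^{4-p})$ for $p\ge2$ and $O(\ell_N^p)$ for $p<2$. For the optimal matching we conclude that
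\begin{equation}\label{varrem}
\E\Var(O|Y)\lesssim A^2N\times\begin{cases}\ell_N^{4-p}\ln N&\text{for }2\le p<4,\\ \ell_N^{2p-2}\ln^2N&\text{for }1<p<2.\end{cases}
\end{equation}
In the \textsc{gP} problem we take $X=\mB$, and the left side is the full variance. In the PP problem we use both choices of $X$ and the Efron--Stein inequality \cite{ES}
\begin{equation}\label{twoblock}
\Var O\le\E\Var(O|\mR)+\E\Var(O|\mB).
\end{equation}

For a smooth function $f$ on $\T$ we need the observables
\begin{equation}
O[f]\coloneqq\sum_i\big[f(\Br_i+\Bm_i)-f(\Br_i)-\Bm_i\cdot\nabla f(\Br_i)\big],\qquad
O^\mu[f]\coloneqq\sum_i\big[f(\Br_i+\Bm_i)-f(\Br_i)\big]m_i^\mu.
\end{equation}
If $X=\mR$ then $(\Br,\Bm)=(\Bx,\Bu)$, and if $X=\mB$ then $(\Br,\Bm)=(\Bx+\Bu,-\Bu)$. In either case Eq.~\eqref{quadratic} holds, with $A=\sup|\nabla^2f|$ for $O[f]$ and $A=2\sup|\nabla f|$ for $O^\mu[f]$. Complex $f$ are split into real and imaginary parts.

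Take $f=e_\Bn$, with $\Bn\ne\mathbf0$ in the PP case and $\Bn\notin L\Z^d$ in the \textsc{gP} case. Some translation preserves the law of the points and multiplies $e_\Bn$ by a phase different from one. Hence $O[e_\Bn]$ and $O^\mu[e_\Bn]$ have zero mean. Moreover, the points $\Br_i+\Bm_i$ are exactly those of $\mB$, which gives the usual mass balance
\begin{equation}\label{balance}
\frac1NO[e_\Bn]=2\pi\mathrm i\,\Bn\cdot\hat\Bm(\Bn)-\hat\rho(\Bn).
\end{equation}

\subsection{Case $p=2$}\label{p2}

We have $\widehat{\nabla\phi}(\Bn)=\Bn\hat\rho(\Bn)/(2\pi\mathrm i|\Bn|^2)$ for $\Bn\neq\mathbf 0$, and $\widehat{\nabla\phi}(\mathbf0)=\mathbf0$. Equation \eqref{balance} therefore gives the component of the error along $\Bn$. For a unit vector $\mathbf t$ orthogonal to $\Bn$, we apply Eq.~\eqref{trans} to the real and imaginary parts of $\mathbf t\,e_\Bn$, recalling that now $\BF_i=\Bu_i$. The two problems differ slightly at this point.

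\begin{description}
\item[Poisson--Poisson problem] With $X=\mR$ we get $N\,\E|\mathbf t\cdot\hat\Bm(\Bn)|^2\le\E(\mathbf t\cdot\Bm_1)^2\lesssim\ell_N^2$. Hence $\varepsilon(\mathbf0)\lesssim\ell_N^2$ and, for $\Bn\ne\mathbf0$,
\begin{equation}\label{epp}
\varepsilon(\Bn)\lesssim\ell_N^2+\frac{\Var O[e_\Bn]}{N|\Bn|^2}.
\end{equation}

\item[Grid--Poisson problem] We must take $X=\mB$, so Eq.~\eqref{trans} bounds the transverse part of $N^{-1}\sum_i\Bm_ie_\Bn(\Br_i+\Bm_i)$. The components of this vector differ from those of $\hat\Bm(\Bn)$ by $O^\mu[e_\Bn]/N$. For $\Bn\notin L\Z^d$ it follows that
\begin{equation}\label{egp}
\varepsilon(\Bn)\lesssim\ell_N^2+\frac{\Var O[e_\Bn]}{N|\Bn|^2}+\sum_\mu\frac{\Var O^\mu[e_\Bn]}N.
\end{equation}
For $\Bn\in L\Z^d$ we have $\hat\Bm(\Bn)=\hat\Bm(\mathbf0)$ and $N\,\E|\widehat{\nabla\phi}(\Bn)|^2\le L^{-2}$. Equation \eqref{trans} with constant $\Bv$ then gives $\varepsilon(\Bn)\lesssim\ell_N^2$.
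\end{description}

By Eq.~\eqref{varrem}, $\Var O[e_\Bn]\lesssim N|\Bn|^4\ell_N^2\ln N$ and $\Var O^\mu[e_\Bn]\lesssim N|\Bn|^2\ell_N^2\ln N$. This proves Eq.~\eqref{macro}.

We turn to the correlation function. For $\Bn\ne\mathbf0$ one has $N\,\E|\hat\rho(\Bn)|^2=\nu$, and so $N\,\E|\widehat{\nabla\phi}(\Bn)|^2=-\nu\hat G_d(\Bn)$. Consequently
\begin{equation}\label{modes}
\big|N\hat C_d(\Bn)+\nu\hat G_d(\Bn)\big|\le\varepsilon(\Bn)+\frac{\sqrt{\nu\,\varepsilon(\Bn)}}{\pi|\Bn|},\qquad N\hat C_d(\mathbf0)=\varepsilon(\mathbf0).
\end{equation}
Summing against the Fourier coefficients of a smooth function $f$, we obtain \emph{in every dimension $d\geq2$}
\begin{equation}\label{corr}
N\int_{\T}f\,C_d=-\nu\int_{\T}f\,G_d+O\big(\ell_N\sqrt{\ln N}\big),
\end{equation}
with a constant depending on $f$ and $d$. When $f$ depends on one coordinate only, this says that $N$ times the wall-to-wall correlation function of $\Bm$ tends to $-\nu G_1$.

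Equation \eqref{macro} also shows that $\sqrt N(\Bm-\nabla\phi)\to0$ in mean square in the Sobolev space $H^{-s}(\T)$, for $s>1+d/2$. In that space $\sqrt N\,\nabla\phi$ is a normalized sum of independent, identically distributed, centered terms of bounded norm. The central limit theorem in Hilbert spaces gives
\begin{equation}\label{clt}
\sqrt N\,\Bm\longrightarrow\sqrt\nu\;\nabla\Delta^{-1}W\qquad\text{in law in }H^{-s}(\T),
\end{equation}
where $W$ is white noise with its zero mode removed. The limit is the curl--free Gaussian free field on the hypertorus.

\subsection{Case $p\ne2$}

Equations \eqref{varrem} and \eqref{balance} hold for all $1<p<4$, and together they give Eq.~\eqref{pgen}. For fixed $\Bn\ne\mathbf0$ it follows that
\begin{equation}
\lim_{N\to\infty}N\,\E\left|\frac{\Bn}{|\Bn|}\cdot\hat\Bm(\Bn)\right|^2=\frac\nu{4\pi^2|\Bn|^2}.
\end{equation}
The longitudinal part of the correlation function is thus given by the Green's function, with an amplitude independent of $p$. We do not determine the transverse part, because for $p\ne2$ Eq.~\eqref{trans} controls the force $|\Bm_i|^{p-2}\Bm_i$ instead of the ray.

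\section{Mesoscopic scales}\label{MS}

From now on $p=2$. The bound \eqref{macro} is smaller than the signal $|\Bn|^{-2}$ only up to $|\Bn|\approx\sqrt L$. To go further we need $S(s)\lesssim s$ on short segments. For the truncated cost \eqref{huber} we have $|\BF_i|\le\tau$ and $\partial_\mu^2w_\tau\le1$, so Eq.~\eqref{sumrule} gives
\begin{equation}\label{Slocal}
S(s)\le s+2\tau\le3s\qquad\text{for }s\ge\tau.
\end{equation}
We first show that a small $\tau$ leaves the optimal matching unchanged with high probability.

\subsection{The longest ray}

Let $D\coloneqq\max_i|\Bm_i|$ and $q\coloneqq10\ln N$, and let $\|\cdot\|_q$ be the $L^q$ norm over the points. We claim that
\begin{equation}\label{longest}
\|D\|_q\lesssim\ell_N\ln^2N.
\end{equation}
For the PP problem in $d\ge3$, moment bounds on the rays with a smaller power of the logarithm are proved in Ref.~\cite{GKT} by regularity theory. We give a convexity argument that covers all our cases.

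Fix $\mR$. A family $(\Bm_i)\in\R^{dN}$ is optimal for its own endpoints if and only if
\begin{equation}
\sum_i|\Bm_i|^2\le\sum_i|\Br_{\pi(i)}+\Bm_{\pi(i)}+\Bz_i-\Br_i|^2\qquad\text{for all $\pi$ and all }\Bz_i\in\Z^d.
\end{equation}
The quadratic terms cancel, so these inequalities define a bounded convex set $V$. It is a Voronoi cell in the picture of matching as a nearest point problem in $\R^{dN}$ \cite{Brenier}. Almost every $\mB$ corresponds to exactly one element of $V$ and one labelling of the endpoints, and this correspondence preserves volume. Given $\mR$, the family of rays is therefore uniform on $V$.

Borell's lemma \cite[Theorem 2.4.6]{BGVV} states that a seminorm $\Phi$ of a log-concave random vector satisfies $\|\Phi\|_b\lesssim(b/a)\|\Phi\|_a$ for $b\ge a\ge1$, with a universal constant. In the \textsc{gP} problem all rays have the same law, so $\|D\|_q\le N^{1/q}\|\Bm_1\|_q\lesssim q\ell_N$, which proves the claim.

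In the PP problem the lemma applies when either set is fixed. Write $\|\cdot\|_{a,\mB}$ for the norm over $\mB$ at fixed $\mR$, and $\|\cdot\|_{a,\mR}$ for the converse. Minkowski's inequality gives $\|\|\Phi\|_{a,\mB}\|_{b,\mR}\le\|\|\Phi\|_{b,\mR}\|_{a,\mB}$ for $b\ge a$. Using Borell's lemma before and after this exchange, we get $\|D\|_{2dq}\lesssim\|D\|_q\eqqcolon t$. We may assume $t\ge\ell_N\ln^2N$.

Let $\omega(\Bx)\coloneqq t^{-d}(1+|\Bx|/t)^{-2d}$, where $|\Bx|$ is the distance from the origin on $\T$, and define
\begin{equation}
U_\Bz^2\coloneqq\frac1N\sum_i\omega(\Br_i-\Bz)|\Bm_i|^2,\qquad \tilde U_\Bz^2\coloneqq\frac1N\sum_i\omega(\Br_i+\Bm_i-\Bz)|\Bm_i|^2.
\end{equation}
Then $U_\Bz$ is a norm of the rays at fixed $\mR$, and $\tilde U_\Bz$ is one at fixed $\mB$. They satisfy $U_\Bz\le\Theta\tilde U_\Bz$, where $\Theta\coloneqq(1+D/t)^d$ has $\|\Theta\|_{2q}\lesssim1$. Translation invariance and $\int\omega\lesssim1$ give $\|\tilde U_\Bz\|_2\lesssim\ell_N$. Applying in turn the inequalities of Borell, H\"older, Minkowski and Borell,
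\begin{equation}\label{U}
\|U_\Bz\|_q\lesssim q\,\big\|\|U_\Bz\|_{1,\mB}\big\|_{q,\mR}\le q\,\|\Theta\|_{2q}\big\|\|\tilde U_\Bz\|_{2,\mB}\big\|_{2q,\mR}\lesssim q\,\big\|\|\tilde U_\Bz\|_{2q,\mR}\big\|_{2,\mB}\lesssim q^2\ell_N.
\end{equation}

We conclude with the standard observation that a long ray forces its neighbors to be long \cite{BJR}. Exchanging two partners shows that $(\Bm_j-\Bm_i)\cdot\boldsymbol\xi\ge-|\boldsymbol\xi|^2$ for every $\boldsymbol\xi\in\Br_j-\Br_i+\Z^d$. Suppose that $|\Bm_i|=D\ge t/2$, and that $\Br_j$ lies within $t/64$ of $\Br_i+t\Bm_i/(16D)$. Then $|\Bm_j|\ge\frac35D-\frac5{64}t\ge D/3$.

By Chernoff's bound, all balls of radius $t/64$ contain at least $\kappa Nt^d$ points of $\mR$, except with probability $O(Ne^{-\kappa\ln^4N})$, for some $\kappa(d)>0$. Outside the exceptional event we thus have $D\le t/2+K\max_\Bz U_\Bz$, where $K=K(d)$ and $\Bz$ runs over a $t$-net of $O(N)$ points. Taking $L^q$ norms and using Eq.~\eqref{U} gives $t\le t/2+O(q^2\ell_N)$. This proves Eq.~\eqref{longest}.

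By Markov's inequality, there is $s_0$ of order $\ell_N\ln^2N$ such that, with probability $1-O(N^{-10})$, we have $D\le s_0$ and every point of $\T$ is within $s_0$ of $\mB$. We show that \emph{on this event the truncated cost with $\tau\coloneqq50s_0$ has the same ground state as the quadratic cost.}

By linear programming duality there are numbers $\varphi_i$ such that the periodic function
\begin{equation}
\psi(\By)\coloneqq\min_{i,\;\Bz\in\Z^d}\Big(\tfrac12|\By+\Bz-\Br_i|^2-\varphi_i\Big)
\end{equation}
satisfies $\varphi_i+\psi(\Br_i+\Bm_i)=|\Bm_i|^2/2$ for all $i$. Suppose that $\mathbf g=\nabla\psi(\By)$ exists and is not zero. The concavity of $\psi(\By)-|\By|^2/2$ gives $(\mathbf g-\Bm_i)\cdot(\By-\Bb)\le|\By-\Bb|^2$ for all $\Bb\in\Br_i+\Bm_i+\Z^d$. Choosing $\Bb$ within $s_0$ of $\By-2s_0\mathbf g/|\mathbf g|$, we find $s_0|\mathbf g|\le9s_0^2+3s_0^2$. Hence $\psi$ is $12s_0$-Lipschitz, and for $|\Bu|>\tau$
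\begin{equation}
\varphi_i+\psi(\Br_i+\Bu)\le\tfrac12s_0^2+12s_0(|\Bu|+s_0)<25s_0|\Bu|<w_\tau(\Bu).
\end{equation}
The dual solution thus remains feasible for $w_\tau$, and it is saturated only by rays on which the two costs agree. The assertion follows.

\subsection{Fluctuations of local observables}

Partition $\T$ into dyadic cubes $Q$ of side $\delta\ge\tau$. For each $Q$ let
\begin{equation}
O_Q\coloneqq\sum_{i:\,\Bx_i\in Q}h_Q(\Bx_i,\BF_i),
\end{equation}
where $h_Q(\Bx,\cdot)$ vanishes at the origin and is $A$-Lipschitz on the ball of radius $\tau$. We claim that, \emph{for the truncated cost, any $Y$, and independent uniform $X$,}
\begin{equation}\label{local}
\sum_Q\Var\av{O_Q}\lesssim A^2N\delta^2\ln^3N.
\end{equation}
The idea is that moving one point cannot affect many cubes strongly at the same time.

For a dyadic cube $P$, let $\mathcal F_P$ be the information consisting of the labels of the $N_P$ points in $P$ and the positions of all other points. Given $\mathcal F_P$, the points in $P$ are independent and uniform. This information increases along the chain of dyadic cubes from $\T$ down to $Q$. Therefore $\Var\av{O_Q}$ is the sum of one martingale contribution for each step $P\to P'$ of the chain and of the final term $\E\Var(\av{O_Q}|\mathcal F_Q)$.

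The Lipschitz condition and Eq.~\eqref{Slocal} give, for any positions of the other points,
\begin{equation}\label{diag}
\int_Q\beta\av{h_Q(\Bx_1,\BF_1);h_Q(\Bx_1,\BF_1)}\,\dd\Bx_1\le3dA^2\delta^d.
\end{equation}
Also $|h_Q|\le A\delta$. By Eq.~\eqref{variance}, $\Var(\av{O_Q}|\mathcal F_Q)\lesssim A^2N_Q\delta^2\ln N$. The final terms therefore add up to $O(A^2N\delta^2\ln N)$.

Now fix a cube $P$ of side $r$ and one of its children $P'$, and condition on $\mathcal F_P$. Examine the points of $P$ one at a time. If a point lies outside $P'$, reveal its position; otherwise reveal only that it lies in $P'$. This procedure leads from $\mathcal F_P$ to $\mathcal F_{P'}$, and it is the same for all $Q\subseteq P'$. When $k$ points are left we are in the setting of Section \ref{FDT}: those $k$ points are uniform on $P$, some others are uniform on $P'$, and the rest are fixed outside $P'$. By Eq.~\eqref{incr}, the variances of the next increments add up to at most
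\begin{equation}\label{step}
2\sum_{Q\subseteq P'}\Var_Po_Q+2A^2\delta^2,
\end{equation}
where $o_Q$ is the function $o$ associated with $O_Q$.

Consider a linear combination $O=\sum_{Q\subseteq P'}\alpha_QO_Q=\sum_ih_i$. The fixed points do not contribute to it. For each random point, Eq.~\eqref{diag} gives $\beta\,\E'\av{h_i;h_i}\lesssim A^2(\delta/r)^d\sum_Q\alpha_Q^2$. Applying Eq.~\eqref{neg} to each of the two groups of random points, we get $\E'\av{O;O}\le2\sum_i\E'\av{h_i;h_i}$. Equation \eqref{dirichlet} then yields
\begin{equation}\label{bessel}
\mathcal D\Big(\sum_Q\alpha_Qo_Q\Big)\lesssim\Gamma\sum_Q\alpha_Q^2,\qquad\Gamma\coloneqq A^2\,\frac{N_P}k\Big(\frac\delta r\Big)^d.
\end{equation}

Let $\Pi_s$ be the average over dyadic cubes of side $s$. In $L^2(P)$, with the normalized measure, we have the orthogonal decomposition
\begin{equation}
1-\Pi_r=(1-\Pi_\delta)+\sum_{\delta<s\le r}(\Pi_{s/2}-\Pi_s),
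\end{equation}
where $s$ is dyadic and the first term is assigned the scale $s=\delta$. Compose the term of scale $s$ with the linear map $\alpha\mapsto\sum_Q\alpha_Qo_Q$. The result has rank at most $(2r/s)^d$; for $s=\delta$ this is because $\alpha$ has at most $(r/\delta)^d$ components. By Eqs.~\eqref{poincare}, \eqref{Slocal} and \eqref{bessel}, its squared operator norm is $O(s^2\Gamma)$. The squared Hilbert--Schmidt norm is at most the product of these two numbers. Hence
\begin{equation}
\sum_{Q\subseteq P'}\Var_Po_Q\lesssim\Gamma r^d\sum_{\delta\le s\le r}s^{2-d}\lesssim A^2\,\frac{N_P}k\,\delta^2\ln N.
\end{equation}
Summing Eq.~\eqref{step} over $k\le N_P$ gives $O(A^2N_P\delta^2\ln^2N)$. Each $P$ has $2^d$ children, the numbers $N_P$ add up to $N$ at each level, and there are $O(\ln N)$ levels. This proves Eq.~\eqref{local}. The bound is uniform in $\beta$, so it holds in the ground state too.

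\subsection{The correlation function at scale $\delta$}

We can now prove Eq.~\eqref{meso}. For bounded $N$ it follows from Eq.~\eqref{macro}, so let $N$ be large. Given $1\le\Lambda\le1/\lambda_N$, choose a dyadic $\delta$ with $1/12<\delta\Lambda\le1/6$. Then $\delta\ge\tau$ and $\Lambda<L$. Fix a smooth function $\chi\ge0$ of integral one supported in the unit ball, and let $f_\Bz(\Bx)\coloneqq\chi((\Bx-\Bz)/\delta)$ on $\T$.

Write $O[f_\Bz]$ in the variables $(\Bx_i,\Bu_i)$ of either set, and replace $\Bu_i$ by the force $\BF_i$ in the ground state of the truncated cost. The new observable equals the old one with probability $1-O(N^{-10})$, and both are $O(N^2)$. The mean square error $O(N^{-6})$ is negligible in what follows.

The new observable involves only points within $2\delta$ of $\Bz$. It is therefore a sum of at most $5^d$ terms of the form $O_Q$, with $A\lesssim\tau/\delta^2$. Let $\Bz$ run over a translate of the lattice $\delta\Z^d$, and apply Eq.~\eqref{local} to each of the resulting $5^d$ families. Integrating over the translates, and using Eq.~\eqref{twoblock} in the PP case, we obtain
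\begin{equation}
\delta^{2d}\sum_\Bn|\hat\chi(\delta\Bn)|^2\Var O[e_\Bn]=\int_{\T}\Var O[f_\Bz]\,\dd\Bz\lesssim N\tau^2\delta^{d-2}\ln^3N.
\end{equation}
The equality is Parseval's identity, with $\hat\chi$ the Fourier transform on $\R^d$. The same argument applies to $O^\mu[f_\Bz]$ with $A\lesssim\tau/\delta$. Since $|\hat\chi(\delta\Bn)|\ge1/2$ for $|\Bn|\le\Lambda$, and $\tau^2\ln^3N\lesssim\lambda_N^2$,
\begin{equation}
\sum_{|\Bn|\le\Lambda}\Var O[e_\Bn]\lesssim N\lambda_N^2\Lambda^{d+2},\qquad
\sum_{|\Bn|\le\Lambda}\Var O^\mu[e_\Bn]\lesssim N\lambda_N^2\Lambda^{d}.
\end{equation}
By Eqs.~\eqref{epp} and \eqref{egp}, the sum of $\varepsilon(\Bn)$ over $\Lambda/2<|\Bn|\le\Lambda$ is $O(\lambda_N^2\Lambda^d)$. Adding the dyadic shells and the zero mode proves Eq.~\eqref{meso}.

Finally, we return to real space. For $\lambda_N\le\delta\le1$, let $\eta_\delta$ be any smoothing kernel with $|\hat\eta_\delta|\le1$ and $\hat\eta_\delta(\Bn)=0$ for $|\Bn|>1/\delta$. Sum Eq.~\eqref{modes} over dyadic shells, using Eq.~\eqref{meso} and the Cauchy--Schwarz inequality on each. The result is
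\begin{equation}\label{real}
\sup_{\Bx\in\T}\Big|N\,(\eta_\delta*C_d)(\Bx)+\nu\,(\eta_\delta*G_d)(\Bx)\Big|\lesssim\frac{\lambda_N}\delta\;\delta^{2-d}.
\end{equation}
At distances of order $\delta$ from the origin, $G_d$ varies by an amount of order $\delta^{2-d}$. The prediction \eqref{prediction} therefore holds at every scale $\delta\gg\lambda_N$.

\section{Conclusions}

We have proved that, for the quadratic \textsc{Ebmp} on the hypertorus, the correlation function of the optimal matching ray is given at large $N$ by $-2G_d/N$ in the PP case and by $-G_d/N$ in the \textsc{gP} case. The result holds for all $d\ge2$, from the size of the system down to a logarithmic multiple of the distance between points, and the macroscopic field is Gaussian in the limit. The restriction to $d\le3$ in earlier work thus reflects no change in the large scale behavior of the rays. For $1<p<4$ the longitudinal correlations do not depend on $p$.

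Some questions remain open. Our estimates concern $C_d$ after smoothing, and they do not give convergence at a single separation. They do not cover the formula of Ref.~\cite{CS} for the normalized ray, which relies on a further Gaussian assumption on individual rays, nor the transverse correlations for $p\ne2$. The transport to the uniform measure studied in Ref.~\cite{GH} would also need a separate argument, because our two correlation inequalities use the fact that each point occupies one row of a permanent.

\end{document}
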